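\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\def\E{\mathbf{E}}
\def\Pr{\mathbf{Pr}}
\def\Var{\mathbf{Var}}
\def\e{\varepsilon}
\def\om{\omega}
\def\cG{\mathcal{G}}
\def\cL{\mathcal{L}}
\def\cE{\mathcal{E}}
\def\cT{\mathcal{T}}
\def\one{\mathbf{1}}
\DeclareMathOperator{\cp}{cap}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Vacant sets and vacant nets of expanders:\\
Uniqueness, locality and small components}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The vertices and the edges missed by the first $t$ steps of a random walk
form its vacant set and its vacant net. Cooper and Frieze found the
thresholds at which these lose their giant component on a random regular
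graph, for simple and non-backtracking walks.

We treat both walks on an arbitrary expander of bounded degree, with no
assumption of randomness, regularity or girth. With high probability, at
all steps simultaneously, the second largest component has size
$O(n^{1-c})$ and the density of the largest is determined by the local
structure of the graph. The phase transition is always continuous. For
regular expanders with few short cycles we obtain the thresholds of Cooper
and Frieze, and an explicit formula for the size of the giant.

If the expander is regular and balls of logarithmic radius contain at most
one cycle, then away from the threshold every component but the giant has
size $O(\log n)$. For the vacant set of the simple walk this proves a
conjecture of \v{C}ern\'y, Teixeira and Windisch.
\end{abstract}

\section{Introduction}

Consider the first $t$ steps of a random walk on a connected graph
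$G=(V,E)$ with $n$ vertices. The unvisited vertices form the \emph{vacant
set}, and the uncrossed edges form the \emph{vacant net}. Each induces a
subgraph of $G$ which shrinks as $t$ grows. On a well connected graph one
expects this subgraph to pass through the Erd\H{o}s--R\'enyi phase
transition in reverse.

For random $r$-regular graphs this is well understood. The threshold for
the vacant set of a simple walk was found by \v{C}ern\'y, Teixeira and
Windisch \cite{CTW} and by Cooper and Frieze \cite{CF1}, and the critical
window was analysed in \cite{CT,BS}. Cooper and Frieze \cite{CF2} then
proved that the vacant net has its threshold at
\begin{equation}\label{CF}
\frac{r(r^2-2r+2)}{2(r-2)^2}\,n\log(r-1)
\end{equation}
steps. Before the threshold there is one giant component, and the others
have size $O(\log n)$. After it all components have size $O(\log n)$. They
also found both thresholds for the non-backtracking walk. Their proofs use
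the fact that the unexplored part of a random graph is again a random
graph, so they do not apply to a given graph $G$.

For given graphs of bounded degree, the closest result is that of
\cite{CTW}. It concerns the vacant set of a simple walk on an $r$-regular
expander in which, for some constant $\e_1>0$,
\begin{equation}\label{sparse}
\text{every ball of radius $\e_1\log n$ contains at most one cycle.}
\end{equation}
That paper locates the threshold. Before the threshold it shows that the
largest component has size $\Omega(n)$ and the second largest has size
$o(n)$. It does not determine the density of the giant, and it conjectures
that the second largest component has size $O(\log n)$ (see the paragraph
after its Theorem 1.3). Dereich \cite{De} studies the local limit of the
trace of a walk on more general graphs, and gives a criterion for that
limit to determine the giant of the vacant set. The torus needs quite
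different methods, see \cite{DG2}.

More is known about independent percolation on expanders. Alon, Benjamini
and Stacey \cite{ABS} proved that the giant is unique. Its density was found
by Krivelevich, Lubetzky and Sudakov \cite{KLS} for large girth, and by
Alimohammadi, Borgs and Saberi \cite{AlBS} for general local limits, away
from the critical point. The second component can be polynomially large
\cite{KLS}. Diskin and Krivelevich \cite{DK} showed that it is logarithmic
for regular expanders whose small subgraphs are sparse.

We prove the corresponding uniqueness, density and small component results
for vacant sets and vacant nets. The first two hold on every bounded degree
expander and at every step, the threshold included. We do not obtain the
$n^{2/3}$ critical window known for random graphs, and we do not consider
the third walk of \cite{CF2}, which prefers unvisited edges.

\paragraph{Notation.}
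A \emph{$(\Delta,\gamma)$-expander} is a connected simple graph of maximum
degree at most $\Delta$ on which the simple random walk has second largest
eigenvalue at most $1-\gamma$. It may be bipartite. An \emph{arc} is an
oriented edge, and $m=2|E|$ is the number of arcs. The walk is simple or
non-backtracking, and its first step is along a uniformly random arc. For
the non-backtracking walk we assume minimum degree at least 3.

We write $\Gamma(t)$ for the graph of either the vacant set or the vacant
net, so each statement below covers four models. We give $\Gamma(t)$ the
vertex set $V$ by adding isolated vertices. Its two largest components are
$C_1(t)$ and $C_2(t)$, and $Z_k(t)$ is the number of vertices in components
of size at least $k$.

Implied constants depend only on $\Delta,\gamma$ and on parameters declared
fixed, and $n$ is assumed large. A quantity is \emph{negligible} if it is
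$O(n^{-K})$ for every $K$. An event holds \emph{quite surely} (q.s.) if it
fails with negligible probability.

\subsection{General expanders: Structure of vacant set and vacant net}

\begin{theorem}\label{main}
There is a constant $c=c(\Delta,\gamma)>0$ such that, on any
$(\Delta,\gamma)$-expander, with probability $1-O(n^{-c})$ the following
hold for all $t\ge0$.
\begin{enumerate}[(i)]
\item $|C_1(t)|=Z_k(t)+O(nk^{-c})$ for all $1\le k\le n^c$.
\item $|C_2(t)|=O(n^{1-c})$.
\item $|C_1(t)|-|C_1(t')|=O\big(n\,((t'-t)/n)^c\big)$ for all $t'>t$.
\end{enumerate}
\end{theorem}

Part (i) says that nearly every vertex whose component looks large locally
belongs to $C_1(t)$. This identifies the density of the giant. A sequence
$G_n$ \emph{converges locally} to a random rooted graph $(H,o)$ if, for
each $R$, the ball of radius $R$ about a uniform vertex of $G_n$ converges
in law to the ball of radius $R$ about $o$. Every sequence of bounded degree
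has such a subsequence. Let $\bar d=\E\deg(o)$. For a finite set $A$ of arcs
of $H$, put
\[
\cp(A)=\sum_{a\in A}\Pr(\text{a walk which has just crossed $a$ crosses no
arc of $A$ later}).
\]
Given $H$, let $\mathcal I^u$ be a random set of arcs with
\begin{equation}\label{inter}
\Pr(\mathcal I^u\cap A=\emptyset)=\exp(-u\cp(A)/\bar d)
\qquad\text{for all finite }A.
\end{equation}
Its existence comes out of our proof. For the simple walk it is the trace
of the random interlacement \cite{Sz,Te}. Delete from $H$ the heads of the
arcs in $\mathcal I^u$ (vacant set) or their underlying edges (vacant net).
Let $\theta(u)$ be the probability that $o$ is left in an infinite
component.

\begin{theorem}\label{local}
If $(\Delta,\gamma)$-expanders $G_n$ converge locally to $(H,o)$, then
\[
\sup_{u\ge0}\left|\frac{|C_1(\lfloor un\rfloor)|}{n}-\theta(u)\right|\to0
\quad\text{in probability.}
\]
The function $\theta$ is H\"older continuous. There is a threshold
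$u^*\in(0,\infty)$ such that $\theta(u)>0$ if and only if $u<u^*$.
\end{theorem}

\subsection{Regular expanders: Thresholds and small components}

Fix $r\ge3$, and define $\alpha_1,\dots,\alpha_r$ and $u^*$ by the following
table.
\[
\renewcommand{\arraystretch}{1.7}
\begin{array}{l|c|c}
&\alpha_j&u^*/\log(r-1)\\\hline
\text{simple, set}&\frac{(r-2)(r+j(r-2))}{r(r-1)}&\frac{r(r-1)}{(r-2)^2}\\
\text{simple, net}&\frac{j(r-2)}{r}\big(\frac1{r-1}+\frac{r-j}{r(r-2)+j}\big)
 &\frac{r(r^2-2r+2)}{2(r-2)^2}\\
\text{non-backtracking, set}&\frac{r+j(r-2)}{r}&\frac{r}{r-2}\\
\text{non-backtracking, net}&\frac{j(2r-1-j)}{r(r-1)}&\frac{r(r-1)}{2(r-2)}
\end{array}
\]

\begin{corollary}\label{regular}
For $r$-regular $(r,\gamma)$-expanders with $o(n)$ cycles of each fixed
length, Theorem \ref{local} holds with $u^*$ as in the table and
\[
\theta(u)=\sum_{j=1}^r(-1)^{j-1}\binom rj e^{-u\alpha_j}y^j,
\]
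where $y$ is the largest solution in $[0,1]$ of
\[
y=\sum_{j=1}^{r-1}(-1)^{j-1}\binom{r-1}{j}e^{-u(\alpha_{j+1}-\alpha_1)}y^j.
\]
\end{corollary}

\begin{theorem}\label{small}
Fix $\e,\sigma>0$. There is a constant $K$ such that, on any $r$-regular
$(r,\gamma)$-expander satisfying \eqref{sparse}, with probability
$1-O(n^{-\sigma})$,
\begin{enumerate}[(i)]
\item $|C_2(t)|\le K\log n$ for all $t\le(1-\e)u^*n$,
\item $|C_1(t)|\le K\log n$ for all $t\ge(1+\e)u^*n$.
\end{enumerate}
\end{theorem}

As $\sigma$ is arbitrary, Theorem \ref{small} holds from any fixed starting
vertex. For the vacant set of the simple walk, part (ii) is in \cite{CTW}
and part (i) contains the conjecture made there. Under \eqref{sparse},
cycles of bounded length are at distance $\Omega(\log n)$ from each other,
so Corollary \ref{regular} also applies. Random regular graphs are
expanders satisfying \eqref{sparse} with high probability (see
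\cite[Section 1]{CTW}). Thus the results of \cite{CF2} on the two sides of
\eqref{CF} are a special case.

\subsection{Outline of the proofs}

We replace the walk by a \emph{cloud}, a Poisson collection of independent
walks of geometric length, called strands. This is a finite version of
Bowen's finitary interlacement \cite{Bo}. Section \ref{cover} shows that
the walk lies inside a cloud which is only slightly larger. The proof joins
strands at their intersections and uses the soft local times of Popov and
Teixeira \cite{PT}. Related couplings in $\mathbb Z^d$ appear in
\cite{DG1}.

Section \ref{general} shows that distinct large vacant components of a
cloud are rarely close together. On an expander this leaves essentially one
large component. We begin with the method of Aizenman, Kesten and Newman
\cite{AKN}, in the volume form given by Hutchcroft's two-ghost inequality
\cite{Hu}. It bounds the number of pairs $(w,C)$ in which the strand $w$
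alone separates the component $C$ from another large component. This does
not suffice, since one strand might account for much of the boundary of
$C$. The main new step, Lemma \ref{returns}, excludes this by exchanging
the future of $w$ with that of an independent strand.

Theorem \ref{small} is proved in Section \ref{reg}, following the plan used
in \cite{DK} for independent percolation. There are no components of
intermediate size, large components come near every vertex, and sprinkling
\cite{AKS} merges them. As in \cite{CTW}, we sprinkle by deleting pieces of
walk.

\section{Graph properties}\label{props}

By Cheeger's inequality, every $U\subseteq V$ sends
$\Omega(\min\{|U|,n-|U|\})$ edges to its complement. In particular, balls
grow exponentially until they contain half the vertices.

\subsection{The walk as a chain on arcs}

The successive arcs of either walk form a Markov chain whose transition
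matrix $Q$ is doubly stochastic. Let $P=(I+Q)/2$, and let
$X_0,X_1,\dots$ be the stationary chain with matrix $P$. Inner products and
norms use counting measure on arcs, and $\|\cdot\|$ is the Euclidean norm.
The Appendix shows that there is a constant $\lambda\in(0,1)$ with
\begin{equation}\label{mix}
\Big|\ip{f}{P^jh}-\frac{\|f\|_1\|h\|_1}{m}\Big|\le\lambda^j\|f\|\,\|h\|
\qquad(f,h\ge0,\ j\ge0).
\end{equation}
Thus $P^j(a,a')\le2/m$ once $j$ exceeds some $O(\log n)$. If $A$ is a set of
arcs and $|A|t=O(n)$, the expected number of visits to $A$ in $t$ steps is
therefore $O(\log n)$ from any start. Repeated use of Markov's inequality
and the strong Markov property gives
\begin{equation}\label{visits}
\text{if $|A|t=O(n)$, then q.s.\ $A$ is visited at most $\log^3n$ times in
$t$ steps.}
\end{equation}

For an edge $e$, let $A_e$ consist of the two arcs of $e$ (vacant net), or
of all arcs whose head is an end of $e$ (vacant set). Then
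$|A_e|\le2\Delta$, and each arc is in at most $\Delta$ of these sets. For a
subgraph $S$ put $A_S=\bigcup_{e\in S}A_e$. Given a set of visited arcs,
call $e$ \emph{open} if no arc of $A_e$ is visited, and \emph{closed}
otherwise. The vacant graph consists of the open edges. Closing an edge
reduces $Z_k$ by at most $2k$, so
\begin{equation}\label{lip}
\text{visiting one more arc reduces $Z_k$ by at most $2\Delta k$.}
\end{equation}

\emph{From now on $t$ counts steps of $X$}, unless we say otherwise, and
$\Gamma(t)$ is the vacant graph of $\{X_0,\dots,X_t\}$. Omitting the steps
at which $X$ stays put recovers the process in the Introduction. (Start the
walk at the head of $X_0$ for the vacant set, and at its tail for the
vacant net. In the latter case the trivial initial graph $G$ is skipped.)
Quite surely, each step $t=O(n)$ of $X$ corresponds to step
$t/2+O(n^{2/3})$ of the walk.

\subsection{Nice vertices of a subtree}

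This subsection is needed only for Theorem \ref{small}. Let $D_R(v)$ be the
subgraph induced by the ball of radius $R$ about $v$. Given $R$ and a
subtree $S$ of $G$, call a vertex $v$ of $S$ \emph{nice} if $D_{R+3}(v)$ is
a tree and its intersection with $S$ is connected.

\begin{lemma}\label{nice}
Let $G$ be $r$-regular and satisfy \eqref{sparse}. For fixed $R$ and
$\eta>0$ there are constants $s_0$ and $0<\beta\le1/2$ such that, in every
subtree with $s\in[s_0,n^\beta]$ vertices, at most $\eta s$ vertices are
not nice.
\end{lemma}

\begin{proof}
Let $b=r^{R+4}$ and $\eta'=\eta/(2b^2)$, and take
$4\beta<\e_1\log(1+\eta')$. We claim that any set $U$ of at most
$n^{2\beta}$ vertices spans at most $(1+\eta')|U|$ edges. Grow a ball $B$ in
$G[U]$ until the next ball $B^+$ satisfies $|B^+|\le(1+\eta')|B|$. This
happens by radius $\frac12\e_1\log n$, so $B^+$ spans at most $|B^+|$ edges.
These include all edges of $G[U]$ meeting $B$. Delete $B$ and use induction.

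Now let $U$ be the set of vertices within distance $R+3$ of the subtree $S$,
so that $|U|\le bs$. Extend $S$ to a spanning tree $S^+$ of $G[U]$. This
omits at most $\eta'bs+1$ edges. If $D_{R+3}(v)$ contains none of them, it
is a subtree of $S^+$, and $v$ is nice. Each omitted edge is in at most $b$
such balls, and $b(\eta'bs+1)\le\eta s$ for $s\ge2b/\eta$.
\end{proof}

\section{Background material on clouds}\label{clouds}

Let $\log^{100}n\le\ell\le n^{1/10}$, and put
\[
\kappa=1/\ell,\qquad N=\kappa m,\qquad\delta=\ell^{-1/10}.
\]
A \emph{strand} is a trajectory $w=(w_0,\dots,w_j)$ of $P$, with
$|w|=j\ge0$ steps. Its mass is
\[
\mu(w)=\kappa^2(1-\kappa)^j\prod_{i=1}^jP(w_{i-1},w_i).
\]
The total mass is $N$. The \emph{cloud of level $\rho$} is the Poisson
process $\om=\om_\rho$ of strands with intensity $\rho\mu$. All levels we
use are $O(1)$. We write $\Gamma(\om)$, $C_i(\om)$ and $Z_k(\om)$ with the
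obvious meanings, and $C(x)$ for the component of $x$. The Mecke formula
\cite[Theorem 4.1]{LP} states that, for $\Phi\ge0$,
\begin{equation}\label{mecke}
\E\sum_{w\in\om}\Phi(w,\om)=\rho\sum_w\mu(w)\,\E\Phi(w,\om+w).
\end{equation}

Fix an arc $a$, and give mass $\mu(w)$ to each pair $(w,i)$ with $w_i=a$.
This is a probability distribution. After shifting the index $i$ to 0, it
consists of independent forward and backward runs from $a$, with matrices
$P$ and $P^{\mathsf T}$, each killed with probability $\kappa$ before every
step. We call it a \emph{strand through $a$}. In particular, the number
$\cL(a)$ of visits of the cloud to $a$ has mean $\rho$.

Let $\cG=\sum_{j\ge0}(1-\kappa)^jP^j$. For $f,h\ge0$, \eqref{mix} and the
preceding description give
\begin{equation}\label{green}
\ip{f}{\cG h}\le\frac{\|f\|\,\|h\|}{1-\lambda}+\frac{\|f\|_1\|h\|_1}{N},
\qquad
\sum_w\mu(w)\Big(\sum_if(w_i)\Big)^2\le2\ip{f}{\cG f}.
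\end{equation}
Hence $\Var\ip{f}{\cL}\le2\rho\ip{f}{\cG f}$ and $\E\|\cL\|^2=O(n)$.

\paragraph{Unvisit probabilities.}
Let $\mu[A]$ be the mass of the strands meeting a set $A$ of arcs. The
cloud misses $A$ with probability $e^{-\rho\mu[A]}$. Clearly
$\mu[A]\le|A|$. By Cauchy--Schwarz and \eqref{green},
$\mu[A]=\Omega(|A|)$ when $|A|\le N$. Put
\[
\cp_R(A)=\sum_{a\in A}\Pr(X_1,\dots,X_R\notin A\mid X_0=a).
\]
Classifying strands by their last visit to $A$ shows that $\mu[A]$ is the
sum over $a\in A$ of the probability that a killed run from $a$ does not
return to $A$. Allowing for a death in the first $R$ steps, and bounding
returns after step $R$ by \eqref{mix}, we obtain
\begin{equation}\label{cap}
|\mu[A]-\cp_R(A)|\le\zeta|A|,\qquad
\zeta=\kappa R+\frac{\lambda^R}{1-\lambda}+\frac{|A|}{N}.
\end{equation}
On an infinite graph $\cp_R(A)$ decreases to $\frac12\cp(A)$ as
$R\to\infty$. The factor $\frac12$ comes from the laziness of $P$.

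\begin{lemma}\label{Zk}
Let $z_k(\rho)=\E Z_k(\om_\rho)$. Then
\[
|z_k(\rho)-z_k(\rho')|=O(kn|\rho-\rho'|),\qquad
\Var Z_k(\om_\rho)=O(k^2n\ell).
\]
There is a constant integer $\rho_0$ with $z_k(\rho_0)\le ne^{-k}$ for
$2\le k\le\sqrt n$.
\end{lemma}

\begin{proof}
The first bound follows from \eqref{lip}. For the second, combine
\eqref{lip} and $\sum_w\mu(w)(|w|+1)^2=O(n\ell)$ with the Poincar\'e
inequality \cite[Theorem 18.7]{LP},
\[
\Var\,\Phi(\om)\le\rho\sum_w\mu(w)\,\E\big(\Phi(\om+w)-\Phi(\om)\big)^2.
\]
Finally, a vertex lies in at most $\Delta^{2k}$ subtrees with $k$ vertices,
and each is open with probability $e^{-\Omega(\rho k)}$.
\end{proof}

\section{Covering the walk by a cloud}\label{cover}

\begin{lemma}\label{transfer}
Let $t=O(n)$.
\begin{enumerate}[(i)]
\item The chain $X$ can be coupled with a cloud of level $t/m+O(\delta)$
which q.s.\ visits all of $X_0,\dots,X_t$, and which visits $O(\delta n)$
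other arcs in expectation.
\item For $i\in\{1,2\}$ and integer $2\le s\le\log^2n$ there is a level
$\rho=t/m+O(\delta)$ such that, up to a negligible additive term,
\[
\Pr(|C_i(t)|\ge s)\le n^2\,\Pr(|C_i(\om_\rho)|\ge s).
\]
\end{enumerate}
\end{lemma}

We use the following form of the soft local time construction
\cite[Section 4]{PT}. Let $\nu$ be a probability measure on a countable set
$\Sigma$. Let $Y_1,\dots,Y_M$ be a Markov chain with initial law $\nu$ and
transition probabilities $q(y,y')\nu(y')$. Let $\xi_1,\dots,\xi_M$ be
exponential variables of mean 1, independent of each other and of the
chain, and put
\[
\Psi(y)=\xi_1+\sum_{i=2}^M\xi_i\,q(Y_{i-1},y).
\]
These can be coupled with a Poisson process of points $(y,v)$ in
$\Sigma\times[0,\infty)$, of intensity $\nu\otimes dv$, with two properties.
The points with $v\le\Psi(y)$ have first coordinates exactly
$Y_1,\dots,Y_M$. The other points, shifted to $(y,v-\Psi(y))$, form a
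Poisson process of the same intensity which is independent of
$(Y_i,\xi_i)_{i\le M}$.

\begin{proof}[Proof of Lemma \ref{transfer}]
\emph{Cutting the walk.}
Let $g=\lceil\ell^{3/4}\rceil$, so that $g\kappa=o(\delta)$. Mark each time
independently with probability $\kappa$. To each time $j$ attach independent
forward and backward runs of $g$ steps from $X_j$. Let $g_1^-=0$, and let
$g_1^+$ and $g_i^\pm$, $i\ge2$, be independent and uniform on
$\{0,\dots,g-1\}$. Set $\tau_0=0$, and let $\tau_i$ be the first marked time
which is at least $\tau_{i-1}+3g-g_i^--g_i^+$.

Form the strand $Y_i$ from $X_{\tau_{i-1}},\dots,X_{\tau_i}$ by adding two
\emph{tails}. These are the first $g_i^-$ steps of the backward run at
$\tau_{i-1}$ and the first $g_i^+$ steps of the forward run at $\tau_i$.
The variables $|Y_i|-3g$ are independent and geometric, whatever the values
of the $g_j^\pm$. By the Chernoff bound, q.s.
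\begin{equation}\label{tau}
|\tau_M-M\ell|\le\delta m/2\qquad\text{for all }M=O(N).
\end{equation}

Call a strand \emph{long} if it has at least $3g$ steps, and \emph{short}
otherwise. Let $\nu$ be the restriction of $\mu$ to long strands, divided by
its mass $N(1-\kappa)^{3g}$. Then $Y_1$ has law $\nu$. For $i\ge2$, given
the earlier strands and all $g_j^\pm$ with $j\le i$, the strand $Y_i$ has
density $m\one\{y_{g_i^-}=X_{\tau_{i-1}}\}$ with respect to $\nu$. Neither
description involves $g_i^+$, so $g_i^+$ is independent of $Y_1,\dots,Y_i$.
Averaging over $g_{i-1}^+$ and $g_i^-$ shows that $(Y_i)$ is a Markov chain
with
\[
q(y,y')=\frac m{g^2}\,
\big|\{(j,j'):0\le j,j'<g,\ y_{|y|-j}=y'_{j'}\}\big|\le m.
\]

\emph{Concentration of $\Psi$.}
Fix $1\le M=O(N)$. Let $y$ be one of the $Y_i$, or an independent sample
from $\nu$. We claim that q.s.
\begin{equation}\label{soft}
|\Psi(y)-M|\le\delta N.
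\end{equation}
Apart from the $\xi_i$, the value $\Psi(y)$ depends only on the first $g$
arcs of $y$ and the last $g$ arcs of each $Y_i$. The first and last $g$ arcs
of a long strand are at least $g$ steps apart. So by \eqref{mix}, given the
earlier strands and its own first $g$ arcs, the last $g$ arcs of $Y_i$ have
density at most $1+m^{-2}$ with respect to a stationary run. As $q\le m$,
the joint law of the $M+1$ segments has density at most $2m$ with respect
to independent stationary runs. It therefore suffices to prove \eqref{soft}
for independent runs.

By \eqref{visits}, q.s.\ no arc occurs more than $\log^3n$ times in the
initial segment of $y$. Condition on such a segment. The terms of $\Psi(y)$
are now independent with mean 1. By \eqref{visits} again, and since q.s.\
$\xi_i\le\log^2n$, each term is q.s.\ at most $\Lambda=mg^{-2}\log^8n$.
Truncation at $\Lambda$ changes the means negligibly and leaves variances
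at most $\Lambda$. Bernstein's inequality now gives \eqref{soft}, because
$\delta^2N/\Lambda\ge\ell^{3/10}/\log^8n\ge\log^{22}n$.

\emph{The cloud.}
Let $\rho_M=(M/N+\delta)(1-\kappa)^{-3g}=M/N+O(\delta)$. Take the strands of
the Poisson points with $v\le M+\delta N$, and add an independent Poisson
process of short strands of intensity $\rho_M\mu$. The result is a cloud
$\om$ of level $\rho_M$. Let $\om'$ consist of these short strands and of
the strands of the shifted points of height at most $2\delta N$. Sample $X$
and the cutting variables from their conditional law given
$Y_1,\dots,Y_M$. Then $\om'$ is independent of them, and it visits any
given arc with probability $O(\delta+(g\kappa)^2)=O(\delta)$.

Apply \eqref{soft} to the $Y_i$ and to the shifted points of height at most
$M+\delta N$, of which there are $O(N)$ in expectation. This gives, q.s.,
\begin{equation}\label{sandwich}
\{Y_1,\dots,Y_M\}\subseteq\om\subseteq\{Y_1,\dots,Y_M\}\cup\om'.
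\end{equation}

\emph{Part (i).}
Take $M=\lceil\kappa t+\delta N\rceil$. By \eqref{tau}, q.s.\
$t\le\tau_M\le t+2\delta m$. The tails contain at most $2gM=O(\delta n)$
arcs. The result follows from \eqref{sandwich}.

\emph{Part (ii).}
If $t<3g$, take $\rho=1/m$. With probability at least $\kappa^2/2$ the cloud
is a single strand with $t$ steps, which is then distributed as
$X_0,\dots,X_t$. This proves the bound, so assume $t\ge3g$.

Let $\cE$ be the event that $|C_i(t)|\ge s$ and no arc occurs more than
$\log^3n$ times in $X_0,\dots,X_t$. The second condition holds q.s.
Condition on $X$, and suppose $\cE$ occurs. Choose an open tree with $s$
vertices in each of the $i$ largest components. Let $A$ be the union of the
sets $A_e$ over their edges, so $|A|=O(\log^2n)$. Consider the event that
\begin{itemize}
\item $t$ is marked, and no time in $[t-3g,t)$ is marked, and
\item no run attached to a marked time before $t$ meets $A$.
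\end{itemize}
Since $P$ is doubly stochastic, the runs attached to marked times before $t$
make at most $2\kappa g|A|\log^3n=o(1)$ visits to $A$ in expectation. So the
event has probability at least $\kappa/2$. When it occurs, $t=\tau_M$ for
some $M$, and this remains true if $g_M^+$ is changed to 0. Let $\cE_M$ be
the event that $\cE$ occurs, $\tau_M=t$, $g_M^+=0$ and $Y_1,\dots,Y_M$ miss
$A$. We have shown that
\[
\sum_M\Pr(\cE_M)\ge\frac{\kappa}{2g}\Pr(\cE).
\]
By \eqref{tau}, the terms with $|M-\kappa t|>\delta N$ have negligible sum.
At most $N$ terms remain, and for each we use the coupling above. Given
$\cE_M$, the strands of $\om'$ miss $A$ with probability
$1-O(\delta|A|)\ge1/2$. If they do, and \eqref{sandwich} holds, then
$\Gamma(\om)$ is a subgraph of $\Gamma(t)$ containing the chosen trees. Thus
$\Pr(\cE_M)\le2\Pr(|C_i(\om_{\rho_M})|\ge s)$ up to a negligible term. As
$4gN/\kappa\le n^2$, the proof is complete.
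\end{proof}

\section{General expanders. Proof of Theorems \ref{main} and \ref{local}}
\label{general}

In this section $\ell=n^{1/10}$, and $\om$ is a cloud of level
$0<\rho\le\rho_0+1$. The estimates are uniform in $\rho$, and are trivial
for $\rho=0$.

\subsection{Pivotal strands}

Let $w\in\om$ and let $C$ be a component of $\Gamma(\om)$ of size at least
$k$. Call $(w,C)$ \emph{$k$-pivotal} if removing $w$ from the cloud joins
$C$ to another component of $\Gamma(\om)$ of size at least $k$.

\begin{lemma}\label{pivotal}
For real $k\ge1$, the expected number of $k$-pivotal pairs is
$O(n/\sqrt k)$.
\end{lemma}

\begin{proof}
Let
\[
F(\om)=\sum_C\min\{|C|/k,1\}=\sum_{x\in V}\frac1{\max\{|C(x)|,k\}}.
\]
Merging components cannot increase $F$. A merger involving $j\ge2$
components of size at least $k$ decreases it by at least $j-1\ge j/2$. Let
$|\om|$ be the number of strands. By \eqref{mecke}, half the expected
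number of pivotal pairs is at most
\begin{equation}\label{cov}
\E\sum_{w\in\om}\big(F(\om)-F(\om-w)\big)
=\sum_{x\in V}\E\frac{|\om|-\rho N}{\max\{|C(x)|,k\}}.
\end{equation}

Explore $C(x)$ by testing, one at a time, the edges incident with the
vertices found so far. To test $e$, reveal all strands meeting $A_e$. The
process stops after $\tau\le\Delta|C(x)|$ tests. Let $M_j$ be the number of
strands revealed by the first $\min\{j,\tau\}$ tests, minus
$\rho\mu[A_S]$, where $S$ is the set of edges tested. At each stage the
unrevealed strands form a Poisson process on the strands missing $A_S$.
Hence $M_j$ is a martingale whose increments have variance at most
$2\Delta\rho$. Also, given the whole exploration, $|\om|-\rho N$ has
conditional mean $M_\tau$.

Split according to the $i\ge0$ for which $\max\{|C(x)|,k\}$ lies in
$[2^ik,2^{i+1}k)$. By Doob's inequality the term of $x$ in \eqref{cov} is at
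most
\[
\sum_{i\ge0}\frac1{2^ik}\,\E\max_{j\le\Delta2^{i+1}k}|M_j|
=\sum_{i\ge0}O\big((2^ik)^{-1/2}\big)=O(k^{-1/2}).\qedhere
\]
\end{proof}

\subsection{Returns of a strand to a component}

Let $L\ge1$ and $1\le R\le\sqrt\ell$ be integers. Implied constants do not
depend on them. Let $B(x)$ be the set of arcs whose head is within distance
$L$ of $x$, and let $B(C)=\bigcup_{x\in C}B(x)$. With $b=\Delta^{L+2}$, we
have $|B(x)|\le b$, and each arc is in at most $b$ of the sets $B(x)$.

A \emph{contact} is a triple $(x,w,i)$ with $w\in\om$ and $w_i\in B(x)$. It
is \emph{persistent} if $|C(x)|\le N$ and $w$ visits $B(C(x))$ more than
$2R$ times after index $i$. A walk independent of $C(x)$ would rarely do
this. The difficulty is that $w$ helps to determine $C(x)$.

\begin{lemma}\label{returns}
The expected number of persistent contacts is $O(b^2n/\sqrt R)$.
\end{lemma}

\begin{proof}
Fix $x$ and $a\in B(x)$. Let $w$ be a strand through $a$, independent of
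$\om$. Let $C$ be the component of $x$ in $\Gamma(\om+w)$, and let $J(w,C)$
be the number of positive indices at which $w$ is in $B(C)$. By
\eqref{mecke}, the expectation we want is
\begin{equation}\label{want}
\rho\sum_x\sum_{a\in B(x)}\Pr\big(|C|\le N,\ J(w,C)>2R\big).
\end{equation}

\emph{Adding a strand.}
Choose $j$ uniformly from $\{1,\dots,R\}$. If $w_j$ exists, let $w'$ be a
fresh strand through $w_j$, and let $C'\subseteq C$ be the component of $x$
in $\Gamma(\om+w+w')$. Let $\mathcal S$ be the event that $w_R$ exists.

Condition on $w\in\mathcal S$, and let $f(a')$ count the occurrences of $a'$
in $w_1,\dots,w_R$. By \eqref{mecke}, the law of $\om+w'$ has density
$\ip{f}{\cL}/(\rho R)$ with respect to the law of $\om$. This density has
mean 1 and variance at most $2\ip{f}{\cG f}/(\rho R^2)$. Now $\|f\|_1=R$,
and \eqref{mix} gives
\[
\E\big(\|f\|^2\one_{\mathcal S}\big)\le2R\sum_{i<R}(\lambda^i+1/m)=O(R).
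\]
So by \eqref{green}, the total variation distance $d(w)$ between the two
laws satisfies
\[
\eta:=\E\big(d(w)\one_{\mathcal S}\big)=O\big((\rho R)^{-1/2}\big).
\]
Since $C'\subseteq C$, it follows that
\begin{equation}\label{stable}
\Pr(\mathcal S,\ |C'|\le N<|C|)
=\Pr(\mathcal S,\ |C'|\le N)-\Pr(\mathcal S,\ |C|\le N)\le\eta.
\end{equation}

\emph{Exchanging futures.}
Suppose $w_j$ exists. The part of $w$ after index $j$ and the part of $w'$
after index 0 are independent killed runs from the same arc. Exchanging
them preserves the joint law. It also preserves the set of visited arcs,
and hence $C'$. At most $R$ of the visits counted by $J(w,C')$ occur by
index $j$. Therefore
\begin{align*}
\Pr(|C|\le N,\ J(w,C)>2R)
&\le\Pr(\mathcal S,\ |C'|\le N,\ J(w,C')>2R)+\eta\\
&\le\Pr(w_j\text{ exists},\ |C'|\le N,\ J(w',C')>R)+\eta\\
&\le\Pr(\mathcal S,\ |C|\le N,\ J(w',C)>R)+2\eta+\kappa R.
\end{align*}
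The first line uses the total variation bound, and the second uses the
exchange. The third uses \eqref{stable}, $C'\subseteq C$ and
$\Pr(\mathcal S)\ge1-\kappa R$. The terms $2\eta+\kappa R$ contribute
$O(bn/\sqrt R)$ to \eqref{want}.

\emph{Summing over components.}
Given $w_j$, the strand $w'$ is independent of $(\om,w)$, and the
conditional mean of $J(w',C)$ is at most $(\cG\one_{B(C)})(w_j)$. Apply
Markov's inequality and then \eqref{mecke} in reverse. The remaining
contribution to \eqref{want} is at most the average over $j$ of
\[
\frac1R\,\E\sum_{C:|C|\le N}\ip{\psi_C}{\cG\one_{B(C)}}.
\]
Here $C$ runs over components of $\Gamma(\om)$, and $\psi_C(a')$ counts the
contacts $(x,w,i)$ with $x\in C$ and $w_{i+j}=a'$. We have
$\sum_C\psi_C\le b\cL$ pointwise, $\sum_C|B(C)|\le bn$, and $|B(C)|\le bN$
for each $C$ in the sum. By \eqref{green} and Cauchy--Schwarz, the sum is at
most
\[
\frac{b\|\cL\|\sqrt{bn}}{1-\lambda}+b^2\|\cL\|_1,
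\]
which has expectation $O(b^2n)$.
\end{proof}

\subsection{Large components other than the largest}

Let $Z_k'(\om)$ count the vertices outside $C_1(\om)$ which lie in
components of size at least $k$.

\begin{lemma}\label{unique}
There is a constant $0<c_1\le1$ such that $\E Z_k'(\om)=O(nk^{-c_1})$ for
$1\le k\le\ell$.
\end{lemma}

\begin{proof}
Call a contact $(x,w,i)$ \emph{decisive} if either
\begin{enumerate}[(a)]
\item $|C(x)|\le N$ and $(w,C(x))$ is $k$-pivotal, or
\item $(w,C(x))$ is $N$-pivotal.
\end{enumerate}
Take $R=\lceil k^{1/3}\rceil$. A pair $(w,C)$ with $|C|\le N$ gives at most
$b(2R+1)$ contacts which are not persistent. By Lemmas \ref{pivotal} and
\ref{returns}, the expected number of contacts of type (a) is
$O(bRn/\sqrt k+b^2n/\sqrt R)$. A strand $w$ is in at most $b(|w|+1)$
contacts, and $\E\sum_{w\in\om}(|w|+1)^2=O(n\ell)$. By Cauchy--Schwarz and
Lemma \ref{pivotal}, the expected number of type (b) is
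\[
O\big(b\,(n\ell)^{1/2}(n/\sqrt N)^{1/2}\big)=O(bn^{33/40}).
\]
Altogether there are $O(b^2nk^{-1/6})$ decisive contacts in expectation.

Let $x\ne y$ be at distance at most $L$, and fix a shortest path $S$ between
them. Let $\cE_{xy}$ be the event that $x$ and $y$ are in distinct
components, both of size at least $k$. Call $w\in\om$ \emph{essential} for
$x,y$ if it meets $A_S$, and $\cE_{xy}$ holds for $\om$ but fails for
$\om-w$. Removing a strand cannot shrink a component, so removing an
essential strand joins $x$ to $y$. As $A_S\subseteq B(x)\cap B(y)$, an
essential strand gives a decisive contact at $x$ or at $y$. This has type
(a) if one of the two components has size at most $N$, and type (b)
otherwise. So the expected numbers $q_{xy}$ of essential strands satisfy
\[
\sum_{x,y}q_{xy}=O(b^3nk^{-1/6}).
\]

Let $p_j$ be the probability that $\cE_{xy}$ holds and exactly $j$ strands
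meet $A_S$. Let $q_j$ be the contribution of this event to $q_{xy}$, and put
$\Lambda=\rho\mu[A_S]=O(L)$. Then $p_0=0$. Each of the $j$ strands is either
essential or can be removed without destroying $\cE_{xy}$, so \eqref{mecke}
gives $jp_j\le q_j+\Lambda p_{j-1}$. By induction,
$p_j\le\sum_{i\le j}q_i\Lambda^{j-i}/(j-i)!$, and therefore
$\Pr(\cE_{xy})\le e^\Lambda q_{xy}$. Let $\Pi$ be the number of ordered
pairs within distance $L$ for which $\cE_{xy}$ holds. We have proved
\[
\E\Pi\le e^{O(L)}nk^{-1/6}.
\]

List the components of size at least $k$ in decreasing order of size, and
place them alternately in two classes. Each class has at least $Z_k'/2$
vertices. Let $A$ and $A'$ be the sets of arcs with heads in the two
classes. By \eqref{mix},
\[
\frac{(Z_k')^2}{4m}\le\ip{\one_A}{P^L\one_{A'}}+\lambda^Lm
\le\Delta\Pi+\lambda^Lm.
\]
Thus $\E(Z_k')^2=O\big(n^2(e^{O(L)}k^{-1/6}+\lambda^L)\big)$. Take
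$L=1+\lfloor c\log k\rfloor$ with $c>0$ a small constant.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $k_0=\lceil n^{1/200}\rceil$, so that $k_0\delta=O(1/k_0)$. Let
$k\le k_0$ and $t\le\rho_0m$. In a cloud, $Z_k$ and $|C_1|$ differ by at
most $Z_k'+k$. So Lemma \ref{unique} gives
\begin{equation}\label{zz}
z_k(\rho)-z_{k_0}(\rho)=O(nk^{-c_1}).
\end{equation}
From Lemma \ref{transfer}(i), \eqref{lip} and Lemma \ref{Zk},
\[
\E|Z_k(t)-z_k(t/m)|=O(k\delta n+k\sqrt{n\ell})=O(n/k_0).
\]
In the same coupling, q.s.
\[
Z_{k_0}(\om)-Z_{k_0}'(\om)\le|C_1(\om)|\le|C_1(t)|\le Z_{k_0}(t)+k_0.
\]
Hence $\E\big||C_1(t)|-z_{k_0}(t/m)\big|=O(nk_0^{-c_1})$.

Put $\eta=k_0^{-c_1/5}$. Each of these two deviations exceeds $\eta n$ with
probability $O(\eta^4)$. Take a union bound over $k\le1/\eta$ and over a
grid of $O(\eta^{-2})$ times from 0 to $\rho_0m$, spaced at most $\eta^2n$
apart. Both $Z_k(t)$ and $|C_1(t)|$ are non-increasing, and $z_k(t/m)$
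changes by $O(\eta n)$ between consecutive grid points. Using \eqref{zz}, we
find that with probability $1-O(\eta)$,
\begin{equation}\label{both}
Z_k(t)=z_k(t/m)+O(\eta n),\qquad|C_1(t)|=z_k(t/m)+O(nk^{-c_1})
\end{equation}
for all $t\le\rho_0m$ and $k\le1/\eta$. For $t>\rho_0m$ both quantities are
$O(nk^{-c_1})$, by monotonicity and Lemma \ref{Zk}. This proves (i), which
is unaffected by omitting the steps at which $X$ stays put.

The other parts follow from (i) after decreasing $c$. For (ii) take
$k=\lfloor n^c\rfloor$, and note that either $|C_2|<k$ or
$|C_2|\le Z_k-|C_1|$. For (iii), with $t,t'$ now steps of the walk, we may
assume $t'-t\le n$. By (i) and \eqref{lip} the difference is
$O(nk^{-c}+k(t'-t))$. Take
$k=\lfloor\min\{n^c,\sqrt{n/(t'-t)}\}\rfloor$.\qed

\subsection{Proof of Theorem \ref{local}}

Step $un$ of the walk corresponds to the level $\rho=2un/m$, which tends to
$2u/\bar d$. Consider an event determined by which arcs within a fixed
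distance of $x$ are visited. By inclusion--exclusion, its probability is a
fixed linear combination of the numbers $e^{-\rho\mu[A]}$, where $A$ runs
over sets of such arcs. By \eqref{cap}, replacing $\mu[A]$ with $\cp_R(A)$
causes an error $O(\lambda^R)+o(1)$. The resulting expression depends only
on $\rho$ and on a ball of fixed radius about $x$.

Choose $x$ uniformly, let $n\to\infty$, and then let $R\to\infty$. The
probability converges in law to the same combination of the numbers in
\eqref{inter}. In particular these combinations are almost surely
non-negative, so \eqref{inter} defines a random set. Moreover
$z_k(2un/m)/n\to\theta_k(u)$, the probability that the component of $o$ has
at least $k$ vertices.

By Lemma \ref{Zk} this convergence is uniform on bounded intervals, and
$\theta_k$ has Lipschitz constant $O(k)$. By \eqref{zz}, and Lemma \ref{Zk}
for large $u$, we have $\theta_k-\theta_{k'}=O(k^{-c_1})$ for all $k'>k$.
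Hence $\theta_k-\theta=O(k^{-c_1})$ uniformly in $u$. The convergence in the
theorem now follows from \eqref{both} and the sentence after it, by letting
$n\to\infty$ and then $k\to\infty$.

Finally, $|\theta(u)-\theta(u')|=O(k^{-c_1}+k|u-u'|)$ for every $k$, so
$\theta$ is H\"older continuous. It is non-increasing, $\theta(0)=1$, and it
vanishes for large $u$. The statement about $u^*$ follows.\qed

\section{Regular expanders. Proof of Corollary \ref{regular} and Theorem
\ref{small}}\label{reg}

\subsection{The vacant graph of the infinite tree}

The graphs in Corollary \ref{regular} converge locally to the $r$-regular
tree $\cT$. Write $\Pr_\cT$ for the law \eqref{inter} on $\cT$. The
description below is due to Teixeira \cite{Te} for the vacant set of the
simple walk. The values $\alpha_j$ for its vacant net, and
$\alpha_1,\alpha_2$ for the non-backtracking walk, appear in \cite{CF2}.

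A walk which has just crossed an edge of $\cT$ never crosses it again with
probability $\chi$, where $\chi=(r-2)/(r-1)$ for the simple walk and
$\chi=1$ for the non-backtracking walk. Let $S$ be a star with $j\ge1$
edges.

For the vacant set, $r+j(r-2)$ arcs leave the vertex set of $S$. As $Q$ is
doubly stochastic, $\cp(A_S)=(r+j(r-2))\chi$. For the vacant net,
$\cp(A_S)=j(\chi+h)$, where $h$ is the probability that a walk which has
just entered the centre along $S$ never uses $S$ again. For the
non-backtracking walk $h=(r-j)/(r-1)$. For the simple walk
\[
h=\frac{r-j}{r}\big(\chi+(1-\chi)h\big),\qquad\text{so}\qquad
h=\frac{(r-j)(r-2)}{r(r-2)+j}.
\]
In all four cases $\cp(A_S)=r\alpha_j$, and $S$ is open with probability
$e^{-u\alpha_j}$.

Given that an edge $e$ is open, the two sides of $e$ are independent. To see
this, let $A,A'$ be finite sets of arcs outside $A_e$, with heads on
opposite sides of $e$. A trajectory cannot pass between them without
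meeting $A_e$. The definition of capacity then gives
\[
\cp(A_e\cup A\cup A')+\cp(A_e)=\cp(A_e\cup A)+\cp(A_e\cup A'),
\]
so the conditional unvisit probabilities factorise. It follows that a
subtree $S\ni o$ with degrees $d_v\ge1$ satisfies
\begin{equation}\label{treeprob}
\Pr_\cT(S\text{ is open})
=e^{-u\alpha_{d_o}}\prod_{v\ne o}e^{-u(\alpha_{d_v}-\alpha_1)}.
\end{equation}
It also follows that the component of $o$ is a Galton--Watson tree. Away
from the root, the offspring generating function $\varphi$ is given by
\[
\varphi(1-y)=\sum_{j=0}^{r-1}\binom{r-1}{j}(-y)^j
e^{-u(\alpha_{j+1}-\alpha_1)}.
\]
The survival probability is the largest root in $[0,1]$ of
$\varphi(1-y)=1-y$. Inclusion--exclusion over the $r$ edges at $o$ gives the
formula for $\theta$. The mean $(r-1)e^{-u(\alpha_2-\alpha_1)}$ equals 1 at
the value $u^*$ in the table. This proves Corollary \ref{regular}.\qed

\subsection{No components of intermediate size}

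For the rest of this section $G$ is as in Theorem \ref{small} and
$\ell=\log^{100}n$. Level $\rho$ corresponds to $u=r\rho/2$, and we put
$\rho^*=2u^*/r$.

\begin{lemma}\label{gap}
Fix a compact set $I\subset[0,\infty)\setminus\{\rho^*\}$. There are
constants $c,\beta>0$ such that, in a cloud of level $\rho\in I$,
\[
\Pr(|C(x)|=s)=O(e^{-cs})\qquad\text{for all }x\in V,\ s\le n^\beta.
\]
\end{lemma}

\begin{proof}
Let $\eta>0$ be a small constant. Choose $R$ large in terms of $\eta$, and
take $s_0,\beta$ from Lemma \ref{nice} with $\eta^2$ in place of $\eta$. We
may assume $s\ge\max\{s_0,2\}$, and that $\zeta\le\eta^3$ in \eqref{cap} for
sets of size $O(s)$. The constants in the terms $O(\eta s)$ below do not
depend on $\eta$.

Let $S\ni x$ be a subtree of $G$ with $s$ vertices and degrees $d_v$. Let
$\cE_S$ be the event that $S$ is open and every edge leaving its vertex set
is closed. If $|C(x)|=s$ then some $\cE_S$ occurs. Fix a covering map
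$\cT\to G$ sending $o$ to $x$, and let $\tilde S\ni o$ be the lift of $S$.
Distinct trees have distinct lifts. Within distance $R+3$ of a nice vertex,
the pair $(G,S)$ is isomorphic to $(\cT,\tilde S)$.

Let $p(d)$ be the probability in $\cT$ that, given $d$ specified edges at a
vertex are open, the other $r-d$ are closed. We first prove
\begin{equation}\label{compare}
\Pr(\cE_S)\le e^{O(\eta s)}\,\Pr_\cT(\tilde S\text{ is open})
\prod_{v\in S}\big(p(d_v)+\eta\big).
\end{equation}
An arc of $A_S$ with a nice head contributes the same amount to
$\cp_R(A_S)$ as its lift does to $\cp_R(A_{\tilde S})$. By \eqref{cap},
$\mu[A_S]\ge\frac12\cp(A_{\tilde S})-O(\eta s)$. Thus $S$ is open with
probability at most $e^{O(\eta s)}\Pr_\cT(\tilde S\text{ is open})$.

Condition on $S$ being open. The cloud is now a Poisson process on the
strands missing $A_S$. For nice $v$, let $A(v)$ be the union of
$A_e\setminus A_S$ over the edges $e\notin S$ at $v$. Let $A$ be the union
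of the sets $A(v)$. A strand missing $A_S$ needs more than $R$ steps to pass
from $A(v)$ to $A(v')$ when $v'\ne v$. Otherwise it would stay inside the
tree $D_{R+3}(v)$ and cross the path of $S$ joining $v$ to $v'$.

Call a strand \emph{shared} if it meets at least two of the sets $A(v)$. By
\eqref{mix}, the restriction $\mathcal H$ of $\sum_{i>R}(1-\kappa)^iP^i$ to
$A\times A$ has norm at most $\zeta$. So the strands missing $A_S$ and
meeting exactly $j$ of the sets have mass at most
$\ip{\one_A}{\mathcal H^{j-1}\one_A}\le|A|\zeta^{j-1}$. Let $J$ count the
nice $v$ for which a shared strand meets $A(v)$. The exponential formula
for a Poisson process gives
\[
\E\,\eta^{-J}\le\exp\Big(\rho|A|\sum_{j\ge2}\zeta^{j-1}\eta^{-j}\Big)
=e^{O(\eta s)}.
\]

Condition also on the shared strands. At each remaining nice $v$, the event
$\cE_S$ requires the unshared strands meeting $A(v)$ to close all $r-d_v$
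edges at $v$ outside $S$. These requirements are independent. Each becomes
more likely if we allow all strands which leave the $d_v$ edges of $S$ at
$v$ open. Its probability is then a conditional probability involving only
the edges at $v$. By \eqref{cap} and inclusion--exclusion, this is at most
$p(d_v)+\eta$ when $R$ is large. Restoring the factors for the other
vertices, each of which is at least $\eta$, costs at most
$\eta^{-J-\eta^2s}$. This proves \eqref{compare}.

It remains to sum over $\tilde S$. As $\varphi(1)=1$ and $\varphi'(1)\ne1$,
compactness gives a constant $c'>0$ such that, for each $\rho\in I$, some
$z\in[1/2,2]$ has $\varphi(z)\le z-c'$. For small $\eta$, therefore,
\begin{equation}\label{fixed}
e^{\sqrt\eta}\big(\varphi(z)+\eta(1+z)^{r-1}\big)\le z.
\end{equation}
Give a vertex with $j$ children the weight
$e^{\sqrt\eta}e^{-u(\alpha_{j+1}-\alpha_1)}(p(j+1)+\eta)$, and give a tree
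the product of its vertex weights. Summed over the $\binom{r-1}j$ choices
of children, the vertex weight is at most the coefficient of $z^j$ on the
left of \eqref{fixed}. By induction on height, the finite subtrees
descending from a given neighbour of $o$ have total weight at most $z$. From
\eqref{treeprob} and \eqref{compare},
\[
\Pr(|C(x)|=s)=O\big(e^{O(\eta s)-\sqrt\eta\,s}(1+z)^r\big).
\]
For small $\eta$ this proves the lemma.
\end{proof}

\subsection{Merging the large components}

Let $k=\lceil\log^2n\rceil$, and call a component \emph{large} if it has at
least $k$ vertices. Quite surely no strand of the cloud has more than
$\ell k$ steps.

\begin{lemma}\label{dense}
Fix $\rho<\rho^*$. Quite surely every vertex is within distance
$L=O(\log\log n)$ of a large component of $\Gamma(\om_\rho)$.
\end{lemma}

\begin{proof}
Let $\theta=\theta(r\rho/2)>0$. By Lemma \ref{gap} there is a constant $s_1$
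with $\Pr(s_1\le|C(x)|<k)\le\theta/4$ for all $x$. By \eqref{cap} and
inclusion--exclusion, there is a constant $R$ such that
$\Pr(|C(x)|\ge s_1)\ge3\theta/4$ whenever $D_R(x)$ is a tree.

Given $v$, choose a set $U$ of $\lceil\ell^3\rceil$ vertices within distance
$L=O(\log\log n)$ of $v$. By \eqref{sparse}, $D_R(x)$ is a tree for all but
$O(1)$ vertices $x\in U$. Discard the strands with more than $\ell k$ steps,
and let $h$ count the vertices of $U$ which are not in large components.
Then $\E h\le(1-\theta/3)|U|$, and so
$\Pr(h\le(1-\theta/6)|U|)\ge\theta/6$.

We use Talagrand's inequality in the following form
\cite[Theorem 7.7.1]{AS}. Let $h$ be a function of independent variables,
each of which can change $h$ by at most $\Lambda$. Suppose that whenever
$h\ge h_0$, the values of some $M$ or fewer variables force $h\ge h_0$. Then
for $y>0$,
\[
\Pr(h\ge h_0)\,\Pr(h\le h_0-y\Lambda\sqrt M)\le e^{-y^2/4}.
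\]
Our variables are the multiplicities of the strands, and
$\Lambda=O(\ell k^2)$ by \eqref{lip}. To force $h=|U|$ it suffices to exhibit
a strand closing each edge leaving $C(x)$, for each $x\in U$. So we may take
$h_0=|U|$ and $M=rk|U|$. This gives
$\Pr(h=|U|)=O(e^{-\Omega(\ell/k^5)})$, which is negligible. Sum over $v$.
\end{proof}

Couple the clouds of all levels by letting strands arrive as a Poisson
process in $\rho$.

\begin{lemma}\label{merge}
Fix $0<\rho_1<\rho_2<\rho^*$. Quite surely all large components of
$\Gamma(\om_{\rho_2})$ lie in one component of $\Gamma(\om_{\rho_1})$.
\end{lemma}

\begin{proof}
Quite surely $\om_{\rho_2}$ has the following properties.
\begin{enumerate}[(a)]
\item Every large component has more than $n^\beta$ vertices.
\item Every vertex is within distance $L$ of a large component.
\item Every strand has at most $\ell k$ steps.
\item For every path $S$ of length at most $2L+1$, at most
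$\log n/\sqrt{\log\log n}$ strands meet $A_S$.
\end{enumerate}
Properties (a) and (b) come from Lemmas \ref{gap} and \ref{dense}. For (d),
there are $n^{1+o(1)}$ paths, and the number of strands meeting each $A_S$
is Poisson with mean $O(\log\log n)$. Condition on such a cloud.

Consider a family of $i\ge1$ large components, comprising at most half of
them. Assign each vertex to a nearest large component. At least $in^\beta$
vertices are assigned to the family, and at least $in^\beta$ are not. So
$\Omega(in^\beta)$ edges join the two sides. Each such edge gives a path of
length at most $2L+1$, within distance $L$ of the edge, from the family to a
large component outside it.

By (c), a strand blocks at most $\log^{O(1)}n$ of these paths. Using (d), we
can greedily choose $in^{\beta-o(1)}$ paths whose sets of blocking strands
are disjoint. Each strand is absent from $\om_{\rho_1}$ independently with
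probability $1-\rho_1/\rho_2$. By (d), the chosen paths are open at level
$\rho_1$ independently, each with probability at least $n^{-o(1)}$. Hence
the probability that some family has no open path is at most
\[
\sum_{i\ge1}n^i\exp\big(-in^{\beta-o(1)}\big),
\]
which is negligible.
\end{proof}

\subsection{Proof of Theorem \ref{small}}

We may assume $\e<1$. Put $\sigma'=\sigma+3$, $\rho_1=(1-\e/3)\rho^*$ and
$\rho_2=(1-\e/4)\rho^*$. Divide $[0,\rho_2]$ into
$\lceil n^{\sigma'+2}\rceil$ equal intervals. With probability
$1-O(n^{-\sigma'})$ at most one strand arrives in each. In that case every
cloud $\om_\rho$ with $\rho\le\rho_2$ equals the cloud at an endpoint of an
interval. Apply Lemma \ref{gap} at all the endpoints. For $K$ large, with
probability $1-O(n^{-\sigma'})$, no level $\rho\le\rho_2$ has a component
with size in $[K\log n,n^\beta]$.

Now lower the level from $\rho_2$, removing one strand at a time. Quite
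surely each removal opens at most $\log^{O(1)}n$ edges. It therefore cannot
build a component of size greater than $n^\beta$ out of components of size
less than $K\log n$. So at every level, each component of size at least
$K\log n$ contains a large component of $\Gamma(\om_{\rho_2})$. By Lemma
\ref{merge},
\[
\Pr\big(|C_2(\om_\rho)|\ge K\log n\big)=O(n^{-\sigma'})
\qquad\text{uniformly for }\rho\le\rho_1.
\]
Apply Lemma \ref{transfer}(ii) with $i=2$, and sum over
$t\le(1-\e/2)\rho^*m$. Quite surely these steps of $X$ cover the first
$(1-\e)u^*n$ steps of the walk. This proves (i).

For (ii), let $\rho_3=\rho_0+2\rho^*$. By Lemma \ref{Zk}, q.s.\ there is no
large component at level $\rho_3$. Lower the level from $\rho_3$ to
$(1+\e/3)\rho^*$ and argue as above. With probability $1-O(n^{-\sigma'})$,
no component of size at least $K\log n$ appears. Apply Lemma
\ref{transfer}(ii) with $i=1$ at $t=\lfloor(1+\e/2)\rho^*m\rfloor$. Quite
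surely this precedes step $(1+\e)u^*n$ of the walk, and $|C_1(t)|$ is
non-increasing.\qed

\section{Appendix: Mixing of the chain on arcs}

We prove \eqref{mix}. Let $f$ be a function on arcs with sum zero. Since $Q$
is doubly stochastic,
\[
\mathcal D:=\ip{f}{(I-Q)f}=\frac12\sum_{a,a'}Q(a,a')\big(f(a)-f(a')\big)^2.
\]
At a vertex $v$ of degree $d$, the permitted transitions from incoming to
outgoing arcs form a bipartite graph. It is $K_{d,d}$ for the simple walk.
It is $K_{d,d}$ less a perfect matching, with $d\ge3$, for the
non-backtracking walk. Both are connected, and each transition has
probability at least $1/\Delta$.

Let $h(v)$ be the value of $f$ on some arc entering $v$. Summing along paths
in these bipartite graphs gives
\[
\sum_v\ \sum_{a\text{ entering or leaving }v}\big(f(a)-h(v)\big)^2
=O(\mathcal D).
\]
Each arc is counted at both its ends, so
$\sum_{vv'\in E}(h(v)-h(v'))^2=O(\mathcal D)$. By the spectral gap of $G$,
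there is a number $\bar h$ with
$\sum_v\deg(v)(h(v)-\bar h)^2=O(\mathcal D)$. Hence
$\|f\|^2\le\|f-\bar h\|^2=O(\mathcal D)$. As $\|Qf\|\le\|f\|$,
\[
\|Pf\|^2\le\tfrac12\|f\|^2+\tfrac12\ip{f}{Qf}
=\|f\|^2-\tfrac12\mathcal D\le\lambda^2\|f\|^2
\]
for a constant $\lambda<1$. The matrix $P$ fixes constants and preserves
the functions with sum zero, so \eqref{mix} follows.\qed

\end{document}
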